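\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EX}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cube}[1]{\{0,1\}^{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Domain Reduction to the Hypercube:\\ A Distance-Preserving Embedding for Monotonicity in Optimal Dimension}
\author{Claude}
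\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an explicit monotone map $\Phi$ from a hypercube of dimension $O_\delta(d\log(nd))$ onto the hypergrid $[n]^d$ with the following property. For \emph{every} function $f\colon[n]^d\to\RR$, the distances to monotonicity of $f$ and $f\circ\Phi$ agree up to a factor $1\pm\delta$. The dimension is optimal up to a constant factor when $n\ge d$. The previous embeddings (Braverman--Khot--Kindler--Minzer, ITCS 2023) use $\poly(n)$ bits per coordinate.

For Boolean functions, we combine this map with the domain reduction of Black--Chakrabarty--Seshadhri (SODA 2020). This reduces all hypergrids, and all products of densities on $\RR^d$, to a hypercube of dimension $\Ot(d)$. As a result, monotonicity algorithms for the hypercube apply to these domains as black boxes, whether they are adaptive, tolerant or quantum. We obtain, for example, a quantum tester with $\Ot(d^{1/4}/\sqrt\eps)$ queries, a classical tester with $\Ot(\sqrt d/\eps^2)$ queries, and an $\Ot(\sqrt{d\log n})$-approximation of the distance to monotonicity for real-valued functions on $[n]^d$.

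The map encodes a coordinate as a sum of binary numbers. We show that averaging a monotone function over its fibers gives a nearly monotone function, and we use a directed Efron--Stein inequality to show that the error does not grow with $d$.
\end{abstract}

\section{Introduction}

A real-valued function $f$ on a partially ordered set is \emph{monotone} if $x\preceq y$ implies $f(x)\le f(y)$. Its \emph{distance to monotonicity} $\eps_f$ is the least fraction of the domain on which $f$ must be altered to make it monotone. A monotonicity tester gets query access to $f$ and a parameter $\eps$. With probability at least $2/3$, it must accept when $\eps_f=0$ and reject when $\eps_f\ge\eps$. The two central domains are the hypercube $\cube d$ and the hypergrid $[n]^d$, both ordered coordinate-wise.

Much is known about the hypercube. Khot, Minzer and Safra~\cite{KMS} test Boolean functions with $\Ot(\sqrt d/\eps^2)$ queries.\footnote{The notation $\Ot$ suppresses factors polylogarithmic in its argument.} There are also a quantum tester~\cite{BB}, algorithms that approximate the distance~\cite{PRW}, and extensions to real-valued functions~\cite{BKR}.

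Carrying these results to the hypergrid has been difficult. For Boolean testing alone, a sequence of five papers~\cite{BCS18,BCS20,BKKM,BCS23a,BCS23b} led to the bound $\eps^{-2}d^{1/2+O(1/\log\log d)}$, with new isoperimetric theorems and random walk analyses along the way. A direct reduction to the hypercube would replace such work, and two have been examined. Black, Chakrabarty and Seshadhri~\cite{BCS20}, henceforth BCS, considered restricting $f$ to a random subcube. They showed that this fails: a random subgrid needs side length $\Omega(\sqrt d)$ to preserve the distance. Braverman, Khot, Kindler and Minzer~\cite{BKKM}, henceforth BKKM, pulled $f$ back to a larger hypercube. This preserves the distance, but multiplies the dimension by $O(n^6)$. These results leave a basic question: \emph{can monotonicity on the hypergrid be reduced to monotonicity on a hypercube of about the same size, without changing the distance?} Our main theorem shows that it can, for all functions at once.

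\begin{theorem}[Embedding Theorem for Hypergrids]\label{thm:main}
For all $n\ge2$, $d\ge1$ and $\delta\in(0,1)$, there is a monotone map $\Phi\colon\cube D\to[n]^d$ with
\[
D=O\big(\delta^{-6}\,d\log(nd/\delta)\big)
\]
such that every $f\colon[n]^d\to\RR$ satisfies
\[
(1-\delta)\,\eps_f\;\le\;\eps_{f\circ\Phi}\;\le\;(1+\delta)\,\eps_f .
\]
The map is deterministic and can be evaluated in time $\poly(D)$.
\end{theorem}

The guarantee is multiplicative even for exponentially small $\eps_f$, and it does not depend on the range of $f$. For fixed $\delta$ and $n\ge d$ the dimension is $O(d\log n)$. This is within a constant factor of the number of bits needed to name a point, and it cannot be improved (\S\ref{sec:lower}).

\medskip\noindent\textbf{Continuous Domains.}
Let $\mu=\prod_i\mu_i$ be a product of probability densities on $\RR^d$. For a measurable Boolean $f$, the distance $\eps_f$ is now the infimum of $\mu(f\ne g)$ over monotone $g$. The domain reduction theorem of BCS replaces such a domain by a hypergrid of side $\poly(d)$, which our map encodes with $O(\log d)$ bits per coordinate. The same argument removes the dependence on $n$ for Boolean functions on $[n]^d$.

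\begin{theorem}[Embedding Theorem for Product Measures]\label{thm:cont}
Let $\mu$ be a product of densities on $\RR^d$, or the uniform measure on $[n]^d$, and let $\delta,\tau\in(0,1/2]$. From $\poly(d/\tau)$ samples of the marginals of $\mu$, one can construct a random monotone map $\Psi$ from $\cube D$ to the domain of $\mu$, with
\[
D=O\big(\delta^{-6}\,d\log(d/(\delta\tau))\big),
\]
that has the following property. For every measurable Boolean $f$, with probability at least $1-\tau$,
\[
(1-\delta)\,\eps_f-\tau\;\le\;\eps_{f\circ\Psi}\;\le\;(1+\delta)\,\eps_f+\tau .
\]
\end{theorem}

\subsection{Consequences for Testing}

A query to $f\circ\Phi$ or $f\circ\Psi$ costs one query to $f$, also in superposition. If $f$ is monotone, so is its pullback. Thus any algorithm that tests or estimates the distance on the hypercube works on the larger domains, with the same error type and the same number of adaptive rounds. In the opposite direction, a lower bound for hypergrids or for Gaussian space gives a lower bound for the hypercube. We record what follows from known hypercube algorithms.

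\begin{corollary}[Boolean functions]\label{cor:bool}
Boolean functions on $[n]^d$, or on $\RR^d$ under a product of densities, admit the following algorithms. All bounds are independent of $n$.
\begin{enumerate}
\item A one-sided, non-adaptive tester with $\Ot(\sqrt d/\eps^2)$ queries.
\item A quantum tester with $\Ot(d^{1/4}/\sqrt\eps)$ queries.
\item A non-adaptive algorithm that, when $\eps_f\ge\alpha$, approximates $\eps_f$ within a factor $\Ot(\sqrt{d\log(2/\alpha)})$ using $\poly(d/\alpha)$ queries.
\end{enumerate}
\end{corollary}

\begin{corollary}[Real-valued functions]\label{cor:real}
Functions $f\colon[n]^d\to\RR$ admit the following algorithms.
\begin{enumerate}
\item A non-adaptive algorithm that, when $\eps_f\ge\alpha$, approximates $\eps_f$ within a factor $\Ot(\sqrt{d\log(nd)})$ using $\poly(d,\log n,1/\alpha)$ queries.
\item A one-sided, non-adaptive tester with $\Ot(r\sqrt{d\log(nd)}/\eps^2)$ queries, when $f$ takes at most $r$ values.
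\end{enumerate}
\end{corollary}

\subsection{Related Work}

Monotonicity testing on the hypercube began with Goldreich et al.~\cite{GGLRS}. For Boolean functions, the tester of~\cite{KMS} is optimal up to logarithmic factors among non-adaptive testers~\cite{CWX}. Adaptive testers need $d^{1/2-o(1)}$ queries~\cite{CCCPS,Minzer}. On hypergrids, Dodis et al.~\cite{DGLRRS} and Berman, Raskhodnikova and Yaroslavtsev~\cite{BRY} gave Boolean testers that are nearly linear in $d$ and independent of $n$. BCS gave the first $o(d)$ tester independent of $n$, and Harms and Yoshida~\cite{HY} simplified and extended that approach. For real-valued functions the complexity at constant $\eps$ is $\Theta(d\log n)$~\cite{CS13,CS14}. Fattal and Ron~\cite{FR} studied distance approximation on hypergrids. Their ratio is $O(d\log r)$ for $n=2$ and image size $r$.

The closest earlier work is that of BKKM, who introduced the idea of pulling $f$ back along a coordinate-wise monotone map from a hypercube. Their embeddings come with monotone right inverses. A right inverse is a chain of $n$ points in the cube, so it forces at least $n-1$ bits per coordinate. We replace that requirement by an $L^2$ inequality.

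Two of our tools build on earlier ideas. The descent argument in Lemma~\ref{lem:es} follows the dynamical proofs of directed Poincar\'e inequalities by Ferreira Pinto~\cite{Fer} and by Fei and Ferreira Pinto~\cite{FF}. It also uses the observation from~\cite{GGLRS,DGLRRS} that repairing one direction does not harm the others. Claim~\ref{clm:groups} is the matching decomposition of Black, Kalemaj and Raskhodnikova~\cite{BKR}, for which we give a short proof in the form we need.

\subsection{Further Remarks}

\noindent\textbf{Other distances.}
The $L^1$ distance to monotonicity is the integral of the distances of the threshold functions~\cite{BRY}, so $\Phi$ preserves it up to $1\pm\delta$ as well. Remark~\ref{rem:erase} treats functions with erased values.

\smallskip\noindent\textbf{What remains open.}
We have not optimized the dependence on $\delta$, and we do not prove that the logarithm in Theorem~\ref{thm:cont} is necessary. Our theorems also do not settle questions that are open on the hypercube, such as the quantum query complexity of monotonicity testing. They show that it suffices to answer such questions there.

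\section{Proving the Embedding Theorem~\ref{thm:main}: Overview}

Suppose that $f\circ\Phi$ is close to a monotone function $g$ on the cube. We must produce a monotone function on the grid that is about as close to $f$. A natural candidate is the average of $g$ over the fibers of $\Phi$. This average need not be monotone, and the following definition says how much error we allow.

Let $\Phi\colon\cube D\to[n]^d$ be monotone and onto, and let $\pi$ be the law of $\Phi(\omega)$ for uniform $\omega$. Let $\cM$ be the cone of monotone real functions on $[n]^d$. For a function $G$ on the grid, $\dist(G,\cM)$ denotes its distance to $\cM$ in $L^2(\pi)$. For $g\colon\cube D\to\RR$, put
\[
\bar g(z):=\EX[g\mid\Phi=z],\qquad \Var_\Phi(g):=\sum_z\pi(z)\,\Var[g\mid\Phi=z].
\]

\begin{definition}[Faithful maps]
The map $\Phi$ is \emph{$\eta$-faithful} if every monotone $g\colon\cube D\to\RR$ satisfies
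\[
\dist(\bar g,\cM)^2\le\eta^2\,\Var_\Phi(g).
\]
\end{definition}

The right-hand side is chosen for two reasons. It is small when $g$ is close to a pullback, and it behaves well under products.

Start with $d=1$. The binary encoding is not faithful for any $\eta$: its fibers are single points, and the least significant bit is monotone on the cube but not on the line. Counting the ones in a string is $0$-faithful, but needs at least $n-1$ bits. We add up $M$ binary numbers instead. Given the sum, there are then about $M/2$ ways to increase it by $2^j$ with a single bit flip, for every $j$. If $\bar g$ decreases along such a step, then $g$ must correlate with all $M$ bits in position $j$. Bessel's inequality bounds the total of these correlations over all positions together. This gives $\eta^2=O(1/M)$.

\begin{lemma}[Line Embedding]\label{lem:line}
For $n\ge2$ and $\eta,\beta\in(0,1/2]$, there is an $\eta$-faithful map $\phi\colon\cube m\to[n]$ with $m=O(\eta^{-4}\log(n/(\eta\beta)))$ whose law satisfies $|n\pi(c)-1|\le\beta$ for all $c\in[n]$. It can be evaluated in time $\poly(m)$.
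\end{lemma}

If errors added up over the coordinates, we would need $\eta\le1/\poly(d)$, and hence $\poly(d)$ bits per coordinate. The next lemma shows that no such loss occurs. Each coordinate is charged only for its own share of the variance on a fiber, and these shares are orthogonal.

\begin{lemma}[Tensorization]\label{lem:tensor}
If $\phi\colon\cube m\to[n]$ is $\eta$-faithful, then so is the map $\Phi(\omega_1,\dots,\omega_d):=(\phi(\omega_1),\dots,\phi(\omega_d))$, for every $d$.
\end{lemma}

It remains to pass from $L^2$ to Hamming distance. Write $\eps_f^\pi$ for the least $\pi$-measure of a set on which $f$ must be altered to make it monotone. To avoid any dependence on the range, we split the violations of $f$ into groups that occupy disjoint regions of the grid. We then apply faithfulness to one Boolean function for each group.

\begin{lemma}[Rounding]\label{lem:round}
Let $\gamma\in(0,1/10]$. Suppose that $\Phi$ is $\gamma^{3/2}$-faithful and that $\max\pi\le2\min\pi$. Then every $f\colon[n]^d\to\RR$ satisfies $\eps_f^\pi\le(1+5\gamma)\,\eps_{f\circ\Phi}$.
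\end{lemma}

\section{Hypercube Embedding: Proof of Theorem~\ref{thm:main}}

Set $\gamma=\delta/10$. Take $\phi$ from Lemma~\ref{lem:line} with $\eta=\gamma^{3/2}$ and $\beta=\gamma/(2d)$, and let $\Phi$ be its $d$-fold product. Then $D=dm=O(\delta^{-6}d\log(nd/\delta))$, and $\Phi$ is $\gamma^{3/2}$-faithful by Lemma~\ref{lem:tensor}. Its law satisfies
\[
1-\gamma\le(1-\beta)^d\le n^d\pi(z)\le(1+\beta)^d\le1+\gamma\qquad\text{for all }z .
\]
Hence $\max\pi\le2\min\pi$, and $(1-\gamma)\eps_f\le\eps_f^\pi\le(1+\gamma)\eps_f$.

The pullback of a monotone function is monotone, so $\eps_{f\circ\Phi}\le\eps_f^\pi\le(1+\delta)\eps_f$. In the other direction, Lemma~\ref{lem:round} gives
\[
\eps_{f\circ\Phi}\ge\frac{1-\gamma}{1+5\gamma}\,\eps_f\ge(1-\delta)\,\eps_f .\tag*{\qed}
\]

\section{Line Embedding: Proof of Lemma~\ref{lem:line}}

In this section $A\lesssim B$ means $A\le CB$ for an absolute constant $C$, and $t_+:=\max(t,0)$.

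\subsection{The map}

Let $M\ge3$ be an integer, which we take to be $\Theta(\eta^{-2})$ at the end. Let $K=2^L$ be the least power of two that is at least $n/\beta$. Put
\[
\Lambda:=\ln(4nM),\qquad N:=\lceil200M^2\Lambda\rceil,\qquad m:=N+LM .
\]
Read a point of $\cube m$ as a string $v\in\cube N$, followed by the binary expansions of $M$ numbers $U=(U_1,\dots,U_M)$ in $\{0,\dots,K-1\}$. With $|v|$ the Hamming weight and $\sigma(U):=U_1+\dots+U_M$, define
\[
X:=K|v|+\sigma(U),\qquad\phi:=\lceil nF(X)\rceil,\qquad\text{where }F(x):=\Pr[X\le x].
\]
The term $K|v|$ is there to make the distribution of $X$ vary slowly. Both $X$ and $\phi$ are monotone in the bits.

Write $P(x):=\Pr[X=x]$. Since $X$ is uniform modulo $K$, we have $P(x)\le1/K$. Therefore $\Pr[\phi\le c]\in(c/n-1/K,\,c/n]$, and $|\pi(c)-1/n|\le1/K\le\beta/n$. The number of $U$ with $\sigma(U)\le s$ equals $\sum_k(-1)^k\binom Mk\binom{s-kK+M}{M}$, where $k$ ranges over $0\le k\le\min(M,s/K)$. So $F$, and hence $\phi$, can be evaluated in time $\poly(m)$.

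\subsection{The fibers}

Let $a:=\sqrt{N\Lambda/2}$ and
\[
I:=\{x\in\ZZ:\ N/2-a\le x/K\le N/2+a+M\}.
\]
Since $0\le\sigma(U)<KM$, Hoeffding's inequality for $|v|$ gives
\begin{equation}\label{eq:tail}
\Pr[X\notin I]\le2e^{-\Lambda}=\frac1{2nM}.
\end{equation}

Let $p(y):=\Pr[|v|=y]$, and extend $\ln p$ to $[0,N]$ by linear interpolation. The number $b:=a+M+1$ satisfies $b/N\le\frac1{20M}+\frac1{100M}$. If the integers $y$ and $y+1$ are within $b$ of $N/2$, then so are the numerator and denominator of $p(y+1)/p(y)=(N-y)/(y+1)$. The logarithm of this ratio is then at most $8b/N\le1/(2M)$ in absolute value. Hence
\begin{equation}\label{eq:lip}
\ln p\ \text{ is $\tfrac1{2M}$-Lipschitz on }\ J:=[N/2-a-M,\ N/2+a+M]\subseteq[0,N].
\end{equation}

For $x\in I$, let $\nu_x$ be the uniform distribution on $\{U:\sigma(U)\equiv x\pmod K\}$. Under $\nu_x$, any $M-1$ of the $U_t$ are independent and uniform. Since $M\ge3$, the $LM$ bits of $U$ are uniform and pairwise independent. On the support of $\nu_x$ define
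\[
y_x(U):=(x-\sigma(U))/K ,
\]
which is an integer in $[x/K-M,\,x/K]\subseteq J$.

We have $P(x)=\frac1K\EX_{\nu_x}[p(y_x)]$. Conditioned on $X=x$, the law of $U$ has density $\rho_x:=p(y_x)/\EX_{\nu_x}[p(y_x)]$ with respect to $\nu_x$. Put $w(x):=p(x/K)/K$. By \eqref{eq:lip},
\begin{equation}\label{eq:weights}
e^{-1/2}\le P(x)/w(x)\le e^{1/2},\qquad e^{-1}\le\rho_x\le e,\qquad|\ln w(x+1)-\ln w(x)|\le1/K,
\end{equation}
whenever the arguments lie in $I$.

Now fix a monotone $g\colon\cube m\to\RR$, and write
\[
G(x):=\EX[g\mid X=x],\qquad V(x):=\Var[g\mid X=x].
\]
Let $\tilde g(y,U)$ be the average of $g(v,U)$ over strings $v$ of weight $y$. It is monotone in the bits of $U$. It is also monotone in $y$, because flipping a random zero of a uniform string of weight $y$ gives a uniform string of weight $y+1$. For $x\in I$, define
\[
Z_x(U):=\tilde g(y_x(U),U),\qquad\widehat G(x):=\EX_{\nu_x}[Z_x].
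\]
Then $G(x)=\EX_{\nu_x}[\rho_xZ_x]$. We first show that dropping the density $\rho_x$ costs little.

\begin{claim}\label{clm:tilt}
For $x\in I$, we have $\Var_{\nu_x}[Z_x]\le eV(x)$ and $(G(x)-\widehat G(x))^2\lesssim V(x)/M$.
\end{claim}

\begin{proof}
By \eqref{eq:weights} and Jensen's inequality,
\[
\Var_{\nu_x}[Z_x]\le\EX_{\nu_x}\big[(Z_x-G(x))^2\big]\le e\,\EX_{\nu_x}\big[\rho_x(Z_x-G(x))^2\big]\le eV(x).
\]
The difference $G(x)-\widehat G(x)$ is the covariance of $Z_x$ and $\rho_x$ under $\nu_x$. By \eqref{eq:lip} and \eqref{eq:weights}, $\rho_x$ is an $O(1/M)$-Lipschitz function of $y_x$. Pairwise independence gives $\Var_{\nu_x}[y_x]=M\,\Var[U_1]/K^2\le M$. Thus $\Var_{\nu_x}[\rho_x]\lesssim1/M$, and Cauchy--Schwarz completes the proof.
\end{proof}

The next claim is where the $M$ copies of each bit position are used. In sums over $x$ that involve $x+2^j$, both points range over $I$.

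\begin{claim}\label{clm:steps}
If $x,x+K\in I$, then $\widehat G(x)\le\widehat G(x+K)$. Moreover,
\[
\sum_{j=0}^{L-1}\sum_xw(x)\big(\widehat G(x)-\widehat G(x+2^j)\big)_+^2\ \lesssim\ \frac1M\sum_{x\in I}w(x)V(x).
\]
\end{claim}

\begin{proof}
The first statement holds because $\nu_{x+K}=\nu_x$ and $y_{x+K}=y_x+1$.

Let $\chi_{t,j}$ be $+1$ if the bit of $U_t$ with place value $2^j$ is one, and $-1$ otherwise. Put
\[
c_{t,j}(x):=\EX_{\nu_x}[Z_x\chi_{t,j}],\qquad c_j(x):=\frac1M\sum_{t=1}^Mc_{t,j}(x).
\]
The $\chi_{t,j}$ have mean zero and are orthonormal under $\nu_x$. By Jensen's inequality, Bessel's inequality and Claim~\ref{clm:tilt},
\begin{equation}\label{eq:bessel}
\sum_jc_j(x)^2\le\frac1M\sum_{t,j}c_{t,j}(x)^2\le\frac{eV(x)}M .
\end{equation}

Let $x'=x+2^j$. Raising the bit $(t,j)$ maps $\nu_x$ conditioned on $\chi_{t,j}=-1$ bijectively to $\nu_{x'}$ conditioned on $\chi_{t,j}=+1$. If it sends $U$ to $U'$, then $y_x(U)=y_{x'}(U')$, and so $Z_x(U)\le Z_{x'}(U')$. Taking expectations,
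\[
\widehat G(x)-c_{t,j}(x)\le\widehat G(x')+c_{t,j}(x').
\]
Averaging over $t$ gives $\widehat G(x)-\widehat G(x')\le c_j(x)+c_j(x')$, and hence
\[
\big(\widehat G(x)-\widehat G(x')\big)_+^2\le2c_j(x)^2+2c_j(x')^2 .
\]
Multiply by $w(x)$ and sum over $x$ and $j$. The claim follows from \eqref{eq:bessel}, since $w(x)\le e\,w(x')$ by \eqref{eq:weights}.
\end{proof}

\subsection{From dyadic steps to monotonicity}

Call a function on $I$ \emph{$h$-monotone} if its value at $x$ is at most its value at $x+h$, whenever both points lie in $I$. We turn the $K$-monotone function $\widehat G$ into a $1$-monotone function by halving the step $L$ times. The squared errors of the rounds add up, so we lose no factor of $L$.

\begin{claim}\label{clm:halve}
There is a non-decreasing $H\colon I\to\RR$ with
\[
\sum_{x\in I}w(x)\big(\widehat G(x)-H(x)\big)^2\le\frac e2\sum_{j=0}^{L-1}\sum_xw(x)\big(\widehat G(x)-\widehat G(x+2^j)\big)_+^2 .
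\]
\end{claim}

\begin{proof}
We construct $2^j$-monotone functions $H_j$ for $j=L,L-1,\dots,0$, starting from $H_L:=\widehat G$.

Given $H_{j+1}$, consider a residue class modulo $2^j$ in $I$. Let $h_1,h_2,\dots$ be the values of $H_{j+1}$ along it, so that $h_i\le h_{i+2}$. Call $(i,i+1)$ a \emph{descent} if $h_i>h_{i+1}$. Descents are disjoint, since two consecutive descents would give $h_i>h_{i+2}$. Obtain $H_j$ by replacing the two values of each descent with their mean.

To see that the new sequence is non-decreasing, consider a descent $(i,i+1)$. Its mean is at least $h_{i+1}\ge h_{i-1}$ and at most $h_i\le h_{i+2}$. If $(i+2,i+3)$ is also a descent, then its mean is no smaller, because $h_i+h_{i+1}\le h_{i+2}+h_{i+3}$. Adjacent entries that belong to no descent are unchanged and already in order. So $H_j$ is $2^j$-monotone.

Now take a descent at the points $x$ and $x'=x+2^j$. Put $s:=H_{j+1}(x)-H_{j+1}(x')>0$ and $u:=\widehat G(x)-\widehat G(x')$. Averaging changes the unweighted squared distance to $\widehat G$ on these two points by
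\[
\tfrac12\big(u^2-(u-s)^2\big)\le\tfrac12u_+^2 .
\]
By \eqref{eq:weights}, the two weights are within a factor $e^{2^j/K}$ of each other. So $\Delta_j:=\sum_xw(x)(\widehat G(x)-H_j(x))^2$ satisfies
\[
\Delta_j\le e^{2^j/K}\Big(\Delta_{j+1}+\frac12\sum_xw(x)\big(\widehat G(x)-\widehat G(x+2^j)\big)_+^2\Big).
\]
We have $\Delta_L=0$ and $\prod_{j<L}e^{2^j/K}\le e$. Take $H:=H_0$.
\end{proof}

Since $\phi$ is a function of $X$, we have $\sum_xP(x)V(x)\le\Var_\phi(g)$. Combining the three claims with \eqref{eq:weights} gives
\begin{equation}\label{eq:fine}
\sum_{x\in I}P(x)\big(G(x)-H(x)\big)^2\lesssim\frac{\Var_\phi(g)}M .
\end{equation}

Finally, we pass from $X$ to $\phi$. Let $B$ be the event $X\in I$. By \eqref{eq:tail} and $\pi(c)\ge1/(2n)$, we have $\Pr[\neg B\mid\phi=c]\le1/M\le1/3$ for every $c$. Define
\[
H^\circ(c):=\EX[H(X)\mid\phi=c,\,B],\qquad G^\circ(c):=\EX[g\mid\phi=c,\,B].
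\]
The function $H^\circ$ is non-decreasing, because the values of $\phi$ correspond to consecutive intervals of $X$. By Jensen's inequality and \eqref{eq:fine},
\[
\sum_c\pi(c)\big(G^\circ(c)-H^\circ(c)\big)^2\lesssim\frac{\Var_\phi(g)}M .
\]
By Cauchy--Schwarz,
\[
|G^\circ(c)-\bar g(c)|=\frac{\big|\EX[(g-\bar g(c))\mathbf 1_{\neg B}\mid\phi=c]\big|}{\Pr[B\mid\phi=c]}\le\frac32\sqrt{\frac{\Var[g\mid\phi=c]}M}.
\]
Together these show that $\dist(\bar g,\cM)^2\le C\,\Var_\phi(g)/M$ for an absolute constant $C\ge1$. Choose $M=\lceil C/\eta^2\rceil$. Then $\phi$ is $\eta$-faithful, and $m=N+LM=O(\eta^{-4}\log(n/(\eta\beta)))$.\qed

\section{Tensorization: Proof of Lemma~\ref{lem:tensor}}

The law $\pi$ of $\Phi$ is a product measure with full support. Let $\cM_i$ be the cone of functions that are monotone in coordinate $i$, so that $\cM=\bigcap_i\cM_i$. We need the following inequality in $L^2(\pi)$. With constant functions in place of monotone ones, it is the Efron--Stein inequality.

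\begin{lemma}[Directed Efron--Stein]\label{lem:es}
Every $G\colon[n]^d\to\RR$ satisfies $\dist(G,\cM)^2\le\sum_{i=1}^d\dist(G,\cM_i)^2$.
\end{lemma}

\begin{proof}
Let $P_i$ be the nearest-point projection onto $\cM_i$, and let $R_iF:=F-P_iF$. We use three standard facts about projections onto a closed convex set: $P_i$ is $1$-Lipschitz, $\dist(\cdot,\cM_i)^2$ is convex, and its gradient at $F$ is $2R_iF$.

The map $P_i$ performs isotonic regression on each line in direction $i$, with the same weights on every line. On a line, its value at position $k$ is $\max_{s\le k}\min_{t\ge k}$ of the weighted mean of the input over $[s,t]$; see~\cite[Section~1.4]{RWD}. So if the input on one line is pointwise below the input on a parallel line, the same holds for the outputs. Hence $P_i$ maps $\cM_j$ into $\cM_j$ for $j\ne i$. It follows that
\[
\dist(P_iF,\cM_j)\le\|P_iF-P_iP_jF\|\le\|F-P_jF\|=\dist(F,\cM_j).
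\]
On the other hand, convexity gives
\[
\dist(P_iF,\cM_j)^2\ge\dist(F,\cM_j)^2-2\langle R_jF,R_iF\rangle .
\]
Therefore $\langle R_iF,R_jF\rangle\ge0$. Writing $\cE(F):=\sum_i\|R_iF\|^2$, we conclude that
\begin{equation}\label{eq:cross}
\Big\|\sum_iR_iF\Big\|^2\ge\cE(F)\qquad\text{for all }F.
\end{equation}

Fix $\lambda>1$, and let $H$ minimize $\|F-G\|+\lambda\sqrt{\cE(F)}$ over all $F$. Suppose that $\cE(H)>0$, and put $u:=\sum_iR_iH$. By \eqref{eq:cross}, $u\ne0$ and
\[
\frac{d}{dt}\sqrt{\cE(H-tu)}\,\Big|_{t=0}=-\frac{\|u\|^2}{\sqrt{\cE(H)}}\le-\|u\| .
\]
Moving from $H$ to $H-tu$ increases the distance to $G$ by at most $t\|u\|$. So it lowers the objective for small $t>0$, which is a contradiction. Thus $\cE(H)=0$, that is, $H\in\cM$. Comparing with $F=G$ gives $\|H-G\|\le\lambda\sqrt{\cE(G)}$. Now let $\lambda$ tend to $1$.
\end{proof}

To prove Lemma~\ref{lem:tensor}, let $g$ be monotone on $\cube{md}$, and define
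\[
g_i:=\EX[g\mid\Phi,\omega_i],\qquad e_i:=g_i-\bar g\circ\Phi .
\]
Fix the values $z_j=\phi(\omega_j)$ for all $j\ne i$. Then $g_i$, as a function of $\omega_i$, is an average of monotone functions on $\cube m$, so it is monotone. Its averages over the fibers of $\phi$ are the values of $\bar g$ on the corresponding line. Applying the faithfulness of $\phi$ on each line and averaging over lines gives
\[
\dist(\bar g,\cM_i)^2\le\eta^2\,\EX[e_i^2].
\]

Conditioned on $\Phi$, the blocks $\omega_1,\dots,\omega_d$ are independent, and $e_i$ is a mean-zero function of $\omega_i$. So the $e_i$ are mutually orthogonal. Also $\EX[(g-\bar g\circ\Phi)\,e_i]=\EX[e_i^2]$. Bessel's inequality now gives $\sum_i\EX[e_i^2]\le\Var_\Phi(g)$. By Lemma~\ref{lem:es},
\[
\dist(\bar g,\cM)^2\le\sum_i\dist(\bar g,\cM_i)^2\le\eta^2\,\Var_\Phi(g).\tag*{\qed}
\]

\section{Rounding: Proof of Lemma~\ref{lem:round}}

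A pair $a\prec b$ is a \emph{violation} if $f(a)>f(b)$. If a set $S$ contains no violation, then $f|_S$ extends to a monotone function: send $z$ to the largest value $f(s)$ with $s\in S$ and $s\preceq z$, or to $\min f$ if there is no such $s$. So it suffices to find a set of large measure that contains no violation.

For sets $A$ and $B$, their \emph{hull} is $\{z:a\preceq z\preceq b\text{ for some }a\in A,\ b\in B\}$.

\begin{claim}[after~\cite{BKR}]\label{clm:groups}
For every $S\subseteq[n]^d$, there are disjoint subsets $A_1,B_1,\dots,A_k,B_k$ of $S$, with $k\ge0$, such that:
\begin{enumerate}
\item each $A_i$ is perfectly matched to $B_i$ by violations;
\item whenever $a\in A_i$, $b\in B_i$ and $a\preceq b$, we have $f(a)>f(b)$;
\item the hulls $C_i$ of the pairs $(A_i,B_i)$ are pairwise disjoint;
\item the set $S\setminus\bigcup_i(A_i\cup B_i)$ contains no violation.
\end{enumerate}
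\end{claim}

\begin{proof}
Consider collections of disjoint pairs $a\prec b$ in $S$. Call a collection \emph{optimal} if it maximizes $\sum(f(a)-f(b))$ and, subject to that, has the fewest pairs. Every pair of an optimal collection is a violation, since otherwise we could delete it. No violation has both endpoints uncovered, since otherwise we could add it.

Fix an optimal collection, and draw an arc from the pair $(a,b)$ to the pair $(a',b')$ when $a\preceq b'$. Let $A_i$ and $B_i$ be the lower and upper endpoints in the $i$th strongly connected component. Items 1 and 4 are immediate. A point of $C_i\cap C_j$ gives arcs in both directions between components $i$ and $j$, which proves item 3.

For item 2, we may assume that $a$ and $b$ belong to different pairs. The corresponding arc lies on a simple directed cycle. Re-pairing along this cycle keeps the sets of lower and upper endpoints, so the new collection is also optimal. It contains $(a,b)$, which is therefore a violation.
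\end{proof}

Let $g$ be a monotone function on the cube with $\Pr[g\ne f\circ\Phi]=\eps':=\eps_{f\circ\Phi}$. For each $z$, put
\[
q^-(z):=\Pr[g<f(z)\mid\Phi=z],\qquad q^+(z):=\Pr[g>f(z)\mid\Phi=z],\qquad q:=q^-+q^+ .
\]
Then $\sum_z\pi(z)q(z)=\eps'$. For $\theta\in[\gamma,1-\gamma]$, consider the set
\[
S:=\{z:\ q^-(z)\le\theta-\gamma\ \text{ and }\ q^+(z)\le1-\theta-\gamma\}.
\]
For uniform $\theta$, the point $z$ is left out with probability at most $q(z)/(1-2\gamma)$. So we may fix $\theta$ such that
\begin{equation}\label{eq:S}
\pi([n]^d\setminus S)\le\frac{\eps'}{1-2\gamma}.
\end{equation}
Apply Claim~\ref{clm:groups} to $S$. We show that each group is small compared with the disagreement inside its hull.

\begin{claim}\label{clm:small}
For every $i$, we have $\pi(A_i\cup B_i)\le2\gamma\sum_{z\in C_i}\pi(z)q(z)$.
\end{claim}

\begin{proof}
Define a Boolean function $h$ on the cube by setting $h(\omega)=1$ exactly when
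\begin{enumerate}
\item[(i)] $a\preceq\Phi(\omega)$ for some $a\in A_i$, and
\item[(ii)] $g(\omega)>f(b)$ for every $b\in B_i$ with $\Phi(\omega)\preceq b$.
\end{enumerate}
Both conditions persist when $\omega$ increases, so $h$ is monotone.

If $z\notin C_i$, then on the fiber of $z$ either (i) fails or (ii) is vacuous. So $h$ is constant on that fiber. If $z\in C_i$, then $h$ is constant on the part of the fiber where $g=f(z)$, so its variance on the fiber is at most $q(z)$. Faithfulness therefore gives
\begin{equation}\label{eq:upper}
\dist(\bar h,\cM)^2\le\gamma^3\,\Var_\Phi(h)\le\gamma^3\sum_{z\in C_i}\pi(z)q(z).
\end{equation}

On the fiber of $a\in A_i$, the inequality $g\ge f(a)$ implies $h=1$, by item 2 of Claim~\ref{clm:groups}. On the fiber of $b\in B_i$, the equality $h=1$ implies $g>f(b)$. Since $a,b\in S$, we get
\[
\bar h(a)\ge1-\theta+\gamma,\qquad\bar h(b)\le1-\theta-\gamma .
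\]
Thus $\bar h$ drops by at least $2\gamma$ along each of the $|A_i|$ disjoint matched pairs. On the two endpoints of such a pair, the squared differences between $\bar h$ and any monotone function sum to at least $2\gamma^2$. Hence
\[
\dist(\bar h,\cM)^2\ge2\gamma^2\,|A_i|\min\pi\ge\frac{\gamma^2}2\,\pi(A_i\cup B_i).
\]
Comparing this with \eqref{eq:upper} proves the claim.
\end{proof}

The hulls are disjoint, so the groups have total measure at most $2\gamma\eps'$. Removing them from $S$ leaves a set with no violation. With \eqref{eq:S}, this gives
\[
\eps_f^\pi\le\frac{\eps'}{1-2\gamma}+2\gamma\eps'\le(1+5\gamma)\,\eps' .\tag*{\qed}
\]

\begin{remark}[Erasures]\label{rem:erase}
Suppose that $f$ is undefined on an $\alpha$ fraction of the grid, and that distances count disagreements only where $f$ is defined. Run the same proof with $S$ restricted to defined points, and bound the variance of $h$ by $1$ on erased fibers. This adds $2\gamma$ times the $\pi$-measure of the erased set to the last display. So the map of Theorem~\ref{thm:main} satisfies $(1-\delta)\eps_f-\delta\alpha\le\eps_{f\circ\Phi}\le(1+\delta)\eps_f$. It changes the fraction of erasures by at most a factor $1\pm\delta$.
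\end{remark}

\section{The Continuous Domain}

Let $\mu$ be as in Theorem~\ref{thm:cont}. Draw $k$ independent samples from each marginal $\mu_i$ and sort them, keeping repeated values as separate elements. This defines a monotone map $T$ from $[k]^d$ to the domain of $\mu$. We use the following result.

\begin{theorem}[{BCS~\cite[Theorems 1.3 and 1.4]{BCS20}}]\label{thm:bcs}
There is an absolute constant $C$ such that every measurable Boolean $f$ satisfies $\EX[\eps_{f\circ T}]\ge\eps_f-Cd/k^{1/7}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
A uniformly random point of the sampled grid has law $\mu$. Restricting monotone approximations of $f$ to the grid therefore shows that $\EX[\eps_{f\circ T}]\le\eps_f$.

Next we show that $\eps_{f\circ T}$ is concentrated. Delete one of the $dk$ samples, and with it one slice of the grid. Let $t$ be the least number of changes that make $f$ monotone on what remains. A monotone function on the smaller grid extends to the full grid by copying an adjacent slice. So $k^d\eps_{f\circ T}$ lies between $t$ and $t+k^{d-1}$, whatever the value of the deleted sample. Hence changing one sample changes $\eps_{f\circ T}$ by at most $1/k$, and McDiarmid's inequality gives
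\[
\Pr\big[\,|\eps_{f\circ T}-\EX[\eps_{f\circ T}]|>\tau/4\,\big]\le2\exp\big(-\tau^2k/(8d)\big).
\]

Take $k=\lceil(4\max(C,1)\,d/\tau)^7\rceil$. By Theorem~\ref{thm:bcs}, we then have $|\eps_{f\circ T}-\eps_f|\le\tau/2$ with probability at least $1-\tau$. Let $\Phi$ be the map of Theorem~\ref{thm:main} for $[k]^d$, and set $\Psi:=T\circ\Phi$. Applying Theorem~\ref{thm:main} to $f\circ T$ completes the proof.
\end{proof}

\section{The Monotonicity Testers}

We use the following algorithms for functions on $\cube D$.
\begin{itemize}
\item A one-sided, non-adaptive tester for Boolean functions with $\Ot(\sqrt D/\eps^2)$ queries~\cite{KMS}.
\item A quantum tester for Boolean functions with $\Ot(D^{1/4}/\sqrt\eps)$ queries~\cite{BB}.
\item A non-adaptive $O(\sqrt{D\log D})$-approximation of the distance with $\poly(D,1/\alpha)$ queries, for real-valued functions whose distance is at least $\alpha$~\cite{PRW,BKR}.
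\item A one-sided, non-adaptive tester with $\Ot(r\sqrt D/\eps^2)$ queries, for functions with at most $r$ values~\cite{BKR}.
\end{itemize}
A constant number of repetitions raises each success probability to $9/10$.

\begin{proof}[Proof of Corollary~\ref{cor:bool}]
For the two testers, sample $\Psi$ from Theorem~\ref{thm:cont} with $\delta=1/2$ and $\tau=\eps/10$. Then $D=O(d\log(2d/\eps))$. Run the hypercube tester on $f\circ\Psi$ with parameter $\eps/3$. A quantum query is simulated by computing $\Psi(\omega)$, querying $f$ there, and uncomputing $\Psi(\omega)$.

If $f$ is monotone, then $f\circ\Psi$ is always monotone. If $\eps_f\ge\eps$, then $\eps_{f\circ\Psi}\ge\eps/3$ with probability at least $9/10$, and so the tester rejects with probability more than $2/3$.

For distance approximation, take $\delta=1/2$ and $\tau=\alpha/10$. With probability at least $9/10$, the distance $\eps_{f\circ\Psi}$ lies in $[0.4\,\eps_f,\,1.6\,\eps_f]$. Run the hypercube algorithm with promise $0.4\,\alpha$ and rescale its output.
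\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
Use Theorem~\ref{thm:main} with $\delta=1/2$, so that $D=O(d\log(nd))$. The function $f\circ\Phi$ takes the same values as $f$, and its distance lies in $[\eps_f/2,\,3\eps_f/2]$. Apply the last two algorithms in the list.
\end{proof}

\section{Lower Bound for Embeddings}\label{sec:lower}

For fixed $\delta$ and $n\ge d$, the dimension in Theorem~\ref{thm:main} is optimal up to a constant factor. Randomization does not help for real-valued functions.

\begin{theorem}
\begin{enumerate}
\item If $\Phi\colon\cube D\to[n]^d$ satisfies $\eps_{f\circ\Phi}>0$ for every non-monotone Boolean $f$, then $D\ge d\log_2n$.
\item Let $n$ be a power of two, and let $\Phi\colon\cube D\to[n]^d$ be a random monotone map. If every $f\colon[n]^d\to\RR$ satisfies $\Pr[\eps_{f\circ\Phi}\ge\eps_f/2]\ge2/3$, then $D=\Omega(d\log n)$.
\end{enumerate}
\end{theorem}

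\begin{proof}
For the first item, suppose that $\Phi$ misses a point $z$. Either the indicator of $z$ or its complement is non-monotone, and both pull back to constant functions. So $\Phi$ is onto, and $2^D\ge n^d$.

For the second item, we use two results of Chakrabarty and Seshadhri. Real-valued functions on $\cube D$ have a one-sided tester with $O(D/\eps)$ queries~\cite{CS13}. For a sufficiently small constant $\eps$, testing real-valued functions on $[n]^d$ needs $\Omega(d\log n)$ queries~\cite{CS14}. Running the hypercube tester on $f\circ\Phi$, for a constant number of independent maps $\Phi$, tests $f$ with $O(D)$ queries. Hence $D=\Omega(d\log n)$.
\end{proof}

\end{document}
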